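\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\genus}{\mathrm{genus}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

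\begin{document}
\title{Dihedral symmetry determines the Lawson surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed embedded minimal surface in $\Sph^3$ which is invariant under a dihedral reflection group, and whose fundamental domain is a disk, is a great sphere or a Lawson surface. Every Lawson surface $\xi_{p,q}$ is characterized in this way, by a group whose order does not depend on $q$. For $p>q$, two reflections and the genus suffice. We also show that $\xi_{p,q}$ is the unique maximizer of the normalized first Laplace eigenvalue among metrics with these symmetries. The special case of two orthogonal mirrors confirms conjectures of Karpukhin--Kusner--McGrath--Stern and Karpukhin--McGrath--Stern in every genus.
\end{abstract}

\maketitle

\section{Introduction}

Metrics which are extremal for the normalized eigenvalue
\[
\bar\lambda_1(M,g)=\lambda_1(M,g)\Area(M,g)
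\]
are induced by minimal immersions into spheres \cite{Nad}. By maximizing $\bar\lambda_1$ under symmetry constraints, Karpukhin, Kusner, McGrath and Stern \cite{KKMS} obtained many embedded minimal surfaces in $\Sph^3$, and Karpukhin, McGrath and Stern \cite{KMS} estimated the areas of these surfaces in large genus. A maximization argument does not identify the surface it produces. Both papers ask whether, in the symmetry classes where this is possible, that surface is one of Lawson's \cite{Law}.

The purpose of this paper is to use eigenvalue optimization to prove \emph{uniqueness}. We obtain a characterization of the entire two-parameter family of Lawson surfaces, with no restriction on genus or area.

\subsection{Uniqueness of the Lawson surfaces}

Regard $\Sph^3$ as the unit sphere in $\C^2$, with coordinates $(z,w)$. For $n\geq2$, put $\alpha=\pi/n$ and let $G=G_n$ be the dihedral group of order $2n$ generated by the reflections
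\[
\sigma_1(z,w)=(z,\bar w),\qquad \sigma_2(z,w)=(z,e^{2i\alpha}\bar w).
\]
Its mirrors meet along the \emph{axis} $\{w=0\}$, and the wedge $\mathcal W=\{0\leq\arg w\leq\alpha\}$ is a fundamental domain.

Let $\Sigma$ be a $G$-invariant closed embedded minimal surface other than a great sphere. It is connected. It cannot be tangent to a mirror, since near such a point it would be the graph of a function equal to its own negative. Thus $\Sigma$ meets the mirrors and the axis orthogonally. If $2k$ is the number of its points on the axis, then
\begin{equation}\label{genus}
\genus(\Sigma)=(n-1)(k-1)+n\bigl(1-\chi(\Sigma\cap\mathcal W)\bigr).
\end{equation}
The last term is nonnegative, and it vanishes exactly when $\Sigma\cap\mathcal W$ is a disk. This is the case for the Lawson surface $\xi_{n-1,k-1}$. Our main result is the converse.

\begin{theorem}\label{main}
Let $n\geq2$, and let $\Sigma\subset\Sph^3$ be a $G_n$-invariant closed embedded minimal surface other than a great sphere, meeting the axis in $2k$ points. If $\Sigma\cap\mathcal W$ is a disk, or equivalently if $\genus(\Sigma)=(n-1)(k-1)$, then $k\geq 2$ and $\Sigma$ is congruent to $\xi_{n-1,k-1}$.
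\end{theorem}

Often the genus alone forces the fundamental domain to be a disk.

\begin{corollary}\label{pq}
For $p>q\geq1$, the Lawson surface $\xi_{p,q}$ is, up to congruence, the only closed embedded minimal surface of genus $pq$ which is invariant under the reflections in two great spheres meeting at the angle $\pi/(p+1)$.
\end{corollary}

Without symmetry, uniqueness is known only in genus zero \cite{Alm} and genus one \cite{Bre}. Kapouleas and Wiygul \cite{KWsym} characterized the Lawson surfaces by their genus and their symmetry group, which has order $8nk$ when $n\neq k$. Kusner, L\"u and Wang \cite{KLW} treated certain subgroups of index two, and Espinar and P\'erez \cite{EP} characterized $\xi_{2,1}$ by a subgroup of order eight. These arguments rely on great circles contained in the surface, which are supplied by symmetries exchanging its two sides. For the group $G_n\times G_k$, generated by reflections, the question was left open in \cite[Remark 4.6]{KWsym}, and it is recorded as open even for $n=2$ in \cite[Section 1.1]{KS}. Theorem \ref{main} shows that one of the two factors is enough. Its case $n=2$ is \cite[Conjecture 1.20]{KKMS}; see also \cite[Conjecture 1.1]{EP}.

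\begin{remark}
The Euclidean counterparts of Theorem \ref{main} are the classification of Scherk's singly periodic surfaces by Meeks and Wolf \cite{MW} (see \cite{Bi} for the non-periodic case) and of Karcher's saddle towers by P\'erez and Traizet \cite{PT}. Saddle towers with $2k$ wings move in a family of dimension $2k-3$. Theorem \ref{main} shows that no such flexibility survives in $\Sph^3$.
\end{remark}

\subsection{$\bar\lambda_1$-maximal metrics}

The proof also gives a sharp eigenvalue bound.

\begin{theorem}\label{eig}
Let $n,k\geq2$, and let $M$ be the surface $\xi_{n-1,k-1}$ with its action of $G_n$. Every $G_n$-invariant metric $g$ on $M$ satisfies
\[
\bar\lambda_1(M,g)\leq 2\,\Area(\xi_{n-1,k-1}),
\]
with equality if and only if $(M,g)$ is homothetic to $\xi_{n-1,k-1}$.
\end{theorem}

Taking $n=2$ yields the following.

\begin{corollary}\label{poly}
Let $(\Omega,g)$ be a $2k$-gon, $k\geq2$. Let $\lambda_1^N$ be its first nonzero Neumann eigenvalue, and let $\lambda_1^{\mathrm{mix}}$ be the smaller of the two lowest eigenvalues with Dirichlet and Neumann conditions on alternate sides. Then
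\[
\Area(\Omega,g)\min\{\lambda_1^N,\lambda_1^{\mathrm{mix}}\}\leq\tfrac12\Area(\xi_{k-1,1}),
\]
with equality for a quarter of $\xi_{k-1,1}$. Moreover, $\Lambda_1(M,\Gamma)=2\Area(\xi_{\gamma,1})$ for every pair $(M,\Gamma)$ of genus $\gamma\geq1$ as in \cite[Theorem 1.1]{KMS} which is of Scherk type.
\end{corollary}

This is \cite[Conjecture 1.7]{KMS}. It is printed there with $\xi_{k,1}$, but the surface whose quarter is a $2k$-gon is $\xi_{k-1,1}$.

\begin{remark}
We use the reflections throughout, and we do not know whether the rotation subgroup of $G_n$ would suffice in Theorem \ref{main}. Kusner's conjecture that $\xi_{\gamma,1}$ has least area among all minimal surfaces of genus $\gamma$ is not addressed here.
\end{remark}

\subsection{Organization}

In Section \ref{S2} we show that the surfaces in Theorem \ref{main} are embedded by first eigenfunctions. The nodal arguments there follow Cheng \cite{Cheng}, and the use of the two-piece property follows \cite{CS,KM}.

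Section \ref{S3} contains the main new idea. From the level curves of the Gauss map we construct $2k-1$ independent invariant variations which decrease area. This is the number of conformal moduli, $2k-3$, plus the two parameters in Hersch's balancing condition \cite{Her}. It follows that \emph{every} surface in our class is a strict local maximum of $\bar\lambda_1$. The comparison of area and energy used for this goes back to \cite{EM}. For $n=2$, and with an additional rotational symmetry, the same count appears in \cite{KWind,KS}.

Two local maxima would be separated by a mountain pass, which is not a local maximum. The difficulty is that the conformal class could degenerate at the pass. In Section \ref{S4} we introduce a barrier on the moduli space and show that it excludes degeneration. In Section \ref{S5} we carry out the mountain pass argument, working with bounded densities as in \cite{NS,Vin}, and prove the results above.

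\section{Equivalent formulation of the uniqueness problem}\label{S2}

Fix $n,k\geq2$. Let $Q$ be a closed disk with $2k$ cyclically ordered boundary points $v_j$, its \emph{vertices}. Call the edge $[v_j,v_{j+1}]$ odd or even according to the parity of $j$. Gluing $2n$ copies of $Q$ gives a closed surface $M$ with a $G$-action, in which $\sigma_1$ fixes the odd edges of $Q$ and $\sigma_2$ fixes the even edges. The fixed set of each reflection $\sigma\in G$ divides $M$ into two connected \emph{halves}.

An invariant conformal structure identifies the quotient of $M$ by the rotations in $G$ with the Riemann sphere, with coordinate $\zeta$. It identifies $Q$ with the closed upper half-plane and the vertices with points $t_j\in\R\cup\{\infty\}$. At $v_j$, a holomorphic coordinate on $M$ is $(\zeta-t_j)^{1/n}$. Let $\Tcal\cong\R^{2k-3}$ be the space of configurations $(t_j)$ modulo $PSL_2(\R)$. Fix a smooth family of invariant metrics $g_c$ on $M$ representing the points $c\in\Tcal$, all with the same area element $dv$. Every invariant metric is conformal to exactly one $g_c$, by exactly one equivariant diffeomorphism preserving $Q$ and its vertices. Both depend smoothly on the metric \cite{EE}.

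Let $\Pcal$ be the compact space of invariant probability measures on $M$, with the weak-$*$ topology. Write $E_c(u)=\int_M|du|_{g_c}^2dv$, and set
\[
\lambda(c,\mu)=\inf_{u\in C^\infty(M)\setminus\R}\frac{E_c(u)}{\int u^2d\mu-(\int u\,d\mu)^2}.
\]
This function is upper semicontinuous on $\Tcal\times\Pcal$. For $\mu=f\,dv$ we write $\lambda(c,f)$; it equals $\bar\lambda_1(M,fg_c)$, and it is at most $8\pi n$ by the Yang--Yau inequality \cite{YY}. Our sign convention is $\Delta=\dv\nabla$.

\begin{definition}
A map $F=(z,w)$ from an invariant subset of $M$ to $\C^2$ is \emph{admissible} if it is equivariant and $w$ maps $Q$ into the closed sector $\{0\leq\arg w\leq\alpha\}$. Let $\Scal\subset\Tcal\times\Pcal$ be the set of pairs $(c,\mu)$ for which there is a nonconstant, admissible, weakly conformal harmonic map $F\colon(M,g_c)\to\Sph^3$ with
\[
|dF|^2dv=\lambda(c,\mu)\,\mu.
\]
\end{definition}

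The components of such a map are first eigenfunctions, and $\lambda(c,\mu)=2\Area(F)$. We will prove that $\Scal$ is a single point.

\subsection{First eigenfunctions}

\begin{lemma}\label{nodal}
Let $u$ be an invariant solution of $\Delta u+Vu=0$, $V\in L^\infty(M)$, with exactly two nodal domains. Then $u$ has at most two zeros on $\partial Q$. At a zero which is not a vertex, $du\neq0$. At a zero which is a vertex, $u$ vanishes to order exactly $n$.
\end{lemma}

\begin{proof}
At a zero of order $m$, the function $u$ is asymptotic to a harmonic polynomial of degree $m$, and its nodal set consists of $2m$ arcs \cite{HW,Cheng}. At a vertex, $n$ divides $m$. Hence the nodal set descends to a graph in the Riemann sphere, with degree $2m$ or $2m/n$ at these points and with two complementary components. By Euler's formula this graph is a Jordan curve, which gives the last two assertions. The curve is invariant under complex conjugation. It contains no arc of $\partial Q$, since $du$ would vanish there. So conjugation fixes at most two of its points.
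\end{proof}

For a reflection $\sigma\in G$, let $\ell_\sigma$ be a nonzero real linear function on the $w$-plane which vanishes on the mirror of $\sigma$.

\begin{lemma}\label{eigenspace}
Let $f\in L^\infty(M)$ be an invariant probability density, and let $\Vcal$ be the eigenspace of $\lambda(c,f)$. Then $\Vcal=\Vcal^G\oplus\Vcal'$, where $\Vcal^G$ is the space of invariant eigenfunctions and both summands have dimension at most two. For every map $F$ with components in $\Vcal$ there is an admissible map $\tilde F$ with components in $\Vcal$ such that $|\tilde F|^2$ and $\langle d\tilde F,d\tilde F\rangle$ are the $G$-averages of $|F|^2$ and $\langle dF,dF\rangle$.
\end{lemma}

\begin{proof}
By Courant's theorem, each nonzero element of $\Vcal$ has two nodal domains. If $\dim\Vcal^G\geq3$, some nonzero $u\in\Vcal^G$ vanishes together with its tangential derivative at a given point of an open edge. Its normal derivative vanishes by symmetry, contradicting Lemma \ref{nodal}.

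A nonzero element which is odd under $\sigma$ has the two halves as its nodal domains. The odd elements therefore form a space $\Vcal_\sigma$ of dimension at most one, and the invariant complement of $\Vcal^G$ is $\Vcal'=\Vcal_{\sigma_1}+\Vcal_{\sigma_2}$.

The $G$-average of $\sum_aF^a\otimes F^a$ is the sum of nonnegative invariant tensors on $\Vcal^G$ and on $\Vcal'$. The first can be written as $\re z\otimes\re z+\im z\otimes\im z$ with $z$ invariant. It remains to write the second in the same way with an admissible $w$.

If $n=2$, the spaces $\Vcal_{\sigma_1}$ and $\Vcal_{\sigma_2}$ carry different characters, and we take $\im w\in\Vcal_{\sigma_1}$ and $\re w\in\Vcal_{\sigma_2}$ nonnegative on $Q$. Suppose that $n\geq3$ and $\Vcal'\neq0$. No reflection is central, and different reflections have different fixed sets. Hence $\Vcal'$ is a plane in which the $n$ spaces $\Vcal_\sigma$ are distinct lines, and $G$ acts irreducibly on it as a reflection group. The evaluation map $M\to(\Vcal')^*$ is equivariant, and it meets the mirror of $\sigma$ only at the fixed points of $\sigma$. It thus sends $Q$ into a chamber whose walls are the mirrors of $\sigma_1$ and $\sigma_2$. We take $w$ to be a nonnegative multiple of this map.
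\end{proof}

\begin{lemma}\label{hopf}
Let $F=(z,w)$ be a nonconstant, admissible, weakly conformal harmonic map $M\to\Sph^3$; here we allow $k=1$. For each reflection $\sigma$, the function $\ell_\sigma(w)$ vanishes only on the fixed set of $\sigma$, and its differential is nonzero there.
\end{lemma}

\begin{proof}
On each half, one of $\pm\ell_\sigma(w)$ is nonnegative and superharmonic. By the strong maximum principle and the Hopf lemma, the claim holds unless $\ell_\sigma(w)\equiv0$. In that case $dF$ has rank at most one at a vertex, because $dz=0$ there by invariance. Conformality gives $dF=0$ at the vertex, so $\ell_{\sigma'}(w)\equiv0$ for every reflection $\sigma'$ by the Hopf lemma. Then $F$ is a weakly conformal map to a circle, and is constant.
\end{proof}

\begin{lemma}\label{theta}
Let $F$ be as in Lemma \ref{hopf}, with $k\geq2$. Suppose that each function $\langle z,a\rangle$, $a\in\C$, either vanishes identically or has exactly two nodal domains. Then $z\neq0$ on $\partial Q$, the map $\theta=\arg z\colon\partial Q\to\Sph^1$ is a homeomorphism, and $F$ is an immersion.
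\end{lemma}

\begin{proof}
Suppose that $\langle z,a\rangle\equiv0$ for some $a\neq0$, so that we may take $z$ real. By Lemma \ref{hopf} and conformality, $F$ immerses each edge into a meridian joining the poles $z=\pm1$, and so maps it from one pole to the other. Then $z$ has $2k\geq4$ zeros on $\partial Q$, contradicting Lemma \ref{nodal}.

Lemma \ref{nodal} therefore applies to every $\langle z,a\rangle$ with $a\neq0$. It shows that $dz\neq0$ away from the vertices. Since $dw\neq0$ at the vertices, the conformal map $F$ is an immersion. The lemma also shows that $z$ and its tangential derivative are linearly independent over $\R$ on the open edges. Near a vertex, $w$ is a local coordinate and
\begin{equation}\label{vertex}
\theta=\theta(v_j)+c_j\re w^n+O(|w|^{n+1}),\qquad c_j\neq0.
\end{equation}
Since $w^n$ changes sign along $\partial Q$ at $v_j$, the map $\theta$ is locally injective on all of $\partial Q$. It takes each value modulo $\pi$ at most twice, so it is a homeomorphism.
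\end{proof}

By Courant's theorem, Lemma \ref{theta} applies to every map representing a point of $\Scal$.

\subsection{Embedded surfaces}

Let $\Sigma$ be as in Theorem \ref{main}. Since $\Sigma$ is connected, the boundary of the disk $\Sigma\cap\mathcal W$ meets both faces of the wedge, so $k\geq1$. Almgren's theorem \cite{Alm} excludes $k=1$. We may thus identify $\Sigma$ with $M$, and the inclusion with an admissible map.

\begin{proposition}\label{yau}
The surface $\Sigma$ has $\lambda_1(\Sigma)=2$, and so defines a point of $\Scal$.
\end{proposition}

\begin{proof}
By Ros's two-piece property \cite{Ros}, every great sphere divides $\Sigma$ into exactly two components. Hence Lemma \ref{theta} applies.

Suppose that $\lambda_1<2$. On a half of $\Sigma$, the function $|\ell_\sigma(w)|$ is a positive Dirichlet eigenfunction with eigenvalue $2$. Thus no first eigenfunction is odd under a reflection, so they are all invariant. It follows that the form
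\[
q(u)=\int_Q|du|^2-2u^2
\]
has index at least two on $H^1(Q)$. By domain monotonicity it is positive definite on $H^1_0(Q)$.

Let $u_0$ solve $\Delta u_0+2u_0=0$ in $Q$, with $u_0=|z|$ on $\partial Q$. Since
\[
\Delta|z|+2|z|=|z||d\theta|^2\geq0,
\]
we have $u_0>|z|$ in the interior. The outward normal derivative of $|z|$ vanishes, so $\varrho=-\partial_\eta u_0/u_0$ is positive on the open edges by the Hopf lemma. It is bounded, because the odd extension of $u_0-|z|$ is $C^1$ near the vertices.

Consider the Steklov problem $\Delta u+2u=0$, $\partial_\eta u=\varsigma\varrho u$. The positive function $u_0$ is its first eigenfunction, with $\varsigma=-1$, and the components of $z$ are eigenfunctions with $\varsigma=0$. Since $q$ has index at least two, a second eigenfunction $u$ has $-1<\varsigma<0$. By Courant's argument the sets $\{u>0\}$ and $\{u<0\}$ are connected. As $Q$ is a disk, there is a proper arc $I\subset\partial Q$ with $u\geq0$ on $I$ and $u\leq0$ on $\partial Q\setminus I$.

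On $\partial Q$, the map $z/u_0=e^{i\theta}$ is a homeomorphism onto the unit circle. Some function $u'=bu_0+\langle z,a\rangle$ is therefore positive in the interior of $I$ and negative outside $\bar I$. Then $\int_{\partial Q}\varrho uu'>0$, contradicting the orthogonality of eigenfunctions.
\end{proof}

\section{Index estimates}\label{S3}

The goal of this section is the following result.

\begin{proposition}\label{locmax}
Every point of $\Scal$ is a strict local maximum of $\lambda$ on $\Tcal\times\Pcal$.
\end{proposition}

Fix a minimal immersion $F=(z,w)$ representing a point of $\Scal$. We use the induced metric, and denote the shape operator by $A$ and the unit normal by $\nu=(N,W)\in\C^2$. Recall that
\begin{equation}\label{gauss}
\Delta\nu+|A|^2\nu=0.
\end{equation}
By Lemma \ref{hopf}, $F$ meets the mirrors orthogonally along the fixed sets, so $\nu$ is equivariant. In particular, $N$ satisfies the Neumann condition on $\partial Q$.

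\begin{lemma}\label{winding}
The map $N$ has no zeros on $\partial Q$, and its winding number there has absolute value $m\geq k-1$. At each zero $p\in Q$, in a conformal coordinate $\xi$,
\[
N=T_p(\xi^{m_p})+O(|\xi|^{m_p+1}),
\]
where $T_p$ is an invertible real linear map. The sign of $\det T_p$ does not depend on $p$, and so $\sum_pm_p=m$.
\end{lemma}

\begin{proof}
If $W(p)=0$, then $\langle z,N(p)\rangle$ vanishes at $p$ together with its differential. By Lemma \ref{nodal}, $W$ vanishes only at vertices. Hence $\Xi=\bar wW$ is real and nonzero on each open edge.

At a vertex, $\bar zN=\epsilon_ji$ with $\epsilon_j=\pm1$. From \eqref{vertex} and the relations $\langle\nu,F\rangle=0$, $\langle\nu,dF\rangle=0$, we obtain
\[
\Xi=-n\epsilon_jc_j\,\bar w^n(1+o(1))\qquad\text{near }v_j.
\]
Comparing the two ends of an edge shows that $\epsilon_jc_j$ has the same sign for all $j$. We choose $\nu$ so that this sign is negative. Then $\Xi>0$ on odd edges and $\Xi<0$ on even edges. The signs of the $c_j$ alternate because $\theta$ is monotone, so the $\epsilon_j$ alternate too.

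Since $\re(\bar zN)=-\re\Xi$, the function $\bar zN$ lies alternately in the open left and right half-planes along the edges, and it equals alternately $i$ and $-i$ at the vertices. Its winding number is therefore $\pm k$. That of $z$ is $\pm1$, so $m\geq k-1$.

Next, take the continuous branch of $\arg W$ on $Q\setminus\{v_j\}$ which vanishes on one odd edge. Near each vertex, $\arg W=-(n-1)\arg w+o(1)$. So this branch equals $0$ on all odd edges and $\alpha-\pi$ on all even edges, and its limiting values at the vertices lie between these two numbers. By \eqref{gauss}, $\dv(|W|^2\nabla\arg W)=0$. The maximum principle gives $\alpha-\pi<\arg W<0$ in the interior of $Q$, and hence $\im\Xi<0$ there.

Complementary minors of a special orthogonal matrix agree up to a fixed sign. Applied to a frame $(F,e_1,e_2,\nu)$, this shows that the Jacobian of $z$ is $\pm\im\Xi$. Thus $dz$ is invertible in the interior of $Q$, with constant orientation. Now $dN=-dz\circ A$. Up to a positive factor, $A$ is the map $X\mapsto\overline{a(\xi)X}$, where $a\,d\xi^2$ is the Hopf differential of the second fundamental form. It is holomorphic, and it is not identically zero because the genus is positive. If $a$ vanishes to order $m_p-1\geq0$ at $p$, integration gives the stated expansion.
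\end{proof}

\begin{lemma}\label{cactus}
The form $q_0(u)=\int_Q|du|^2-|A|^2u^2$ is nonpositive on a space of Lipschitz functions of dimension $2m+1$.
\end{lemma}

\begin{proof}
Replacing $N$ by $\bar N$ if necessary, we may assume that $\det T_p>0$. Let $\vartheta=\arg N$. By \eqref{gauss}, the smooth $1$-form
\[
\im(\bar N\,{*dN})=|N|^2\,{*d\vartheta}
\]
is closed, and its restriction to $\partial Q$ vanishes. It therefore equals $d\psi$ for a function $\psi$ with $\psi|_{\partial Q}=0$. Near a zero $p$ of $N$,
\[
d\psi=-\tfrac12\det T_p\;d|\xi|^{2m_p}+O(|\xi|^{2m_p}),
\]
so $p$ is an isolated critical point of $\psi$ and a strict local maximum. Elsewhere $\dv(|N|^{-2}\nabla\psi)=0$. Hence $\psi$ has no interior local minimum, and it is positive in the interior.

The remaining critical points of $\psi$ are those of $\vartheta$. They are isolated in $M$, so there are finitely many. We call those in the interior of $Q$ \emph{saddles}. At a saddle $s$, the function $\psi-\psi(s)$ is asymptotic to a harmonic polynomial of some degree $r_s+1\geq2$. Let $l$ be the number of zeros of $N$. For small $\varepsilon>0$, the components of $\{\psi\geq\varepsilon\}$ are disks, by the minimum principle. The Poincar\'e--Hopf theorem then gives
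\begin{equation}\label{PH}
\sum_sr_s\leq l-1.
\end{equation}

The function $\vartheta$ is constant on the gradient lines of $\psi$. Exactly $r_s+1$ ascending lines leave a saddle $s$, and the same number end there. Every other ascending line ends at a zero $p$ of $N$. The lines ending at $p$ are parametrized by a lift of $\vartheta$ to the circle $\R/2\pi m_p\Z$.

For each zero $p$, choose a real trigonometric polynomial
\[
\varphi_p(\vartheta)=\sum_{|j|\leq m_p}a_{p,j}e^{ij\vartheta/m_p},
\]
and for each saddle $s$ choose a number $\varphi_s$. Define a function $\varphi$ on the interior of $Q$, minus the zeros of $N$, as follows. On a line ending at $p$ put $\varphi=\varphi_p(\vartheta)$. At $s$, and on the lines ending at $s$, put $\varphi=\varphi_s$. We require that $\varphi=\varphi_s$ also on the $r_s+1$ lines leaving $s$. By \eqref{PH}, the functions $\varphi$ obtained in this way form a space of dimension at least
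\[
\sum_p(2m_p+1)+\sum_s\bigl(1-(r_s+1)\bigr)\geq2m+1.
\]

Each $\varphi$ is smooth away from the saddles and the finitely many lines ending at them. It is also continuous. Indeed, let $x$ be a saddle $s$ or a point on a line ending at $s$. The ascending line through a point near $x$ either ends at $s$ or follows closely one of the lines leaving $s$. By downward induction on $\psi(s)$, the function $\varphi$ is continuous at the points of these lines, where it equals $\varphi_s$. So it is continuous at $x$. Since $|d\varphi|\leq C|d\vartheta|$ almost everywhere, $u=|N|\varphi$ is Lipschitz.

Integrating by parts with $\Delta|N|+|A|^2|N|=|N||d\vartheta|^2$, we find
\[
q_0(u)=\int_Q|N|^2\bigl(|d\varphi|^2-\varphi^2|d\vartheta|^2\bigr).
\]
The measure $|N|^2|d\vartheta|^2\,d\Area$ equals $|d\psi\wedge d\vartheta|$. On all but finitely many of the lines ending at $p$, the function $\psi$ ranges over the whole interval $(0,\psi(p))$. Therefore
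\[
q_0(u)=\sum_p\psi(p)\int_0^{2\pi m_p}\bigl(\varphi_p'^2-\varphi_p^2\bigr)\,d\vartheta\leq0,
\]
because every frequency occurring in $\varphi_p$ is at most one.
\end{proof}

We can now prove the main result of this section.

\begin{proof}[Proof of Proposition \ref{locmax}]
Let $F$ represent $(c_0,\mu_0)\in\Scal$, and put $\lambda_0=\lambda(c_0,\mu_0)$. On invariant functions, the second variation of area is $2n\bigl(q_0(u)-2\int_Qu^2\bigr)$. By Lemmas \ref{winding} and \ref{cactus} and approximation, it is negative definite on a space $Y$ of smooth invariant functions with $\dim Y=2k-1$.

For small $y\in Y$, reparametrize the immersion $\exp_F(y\nu)$ as an equivariant conformal map $F_y=(z_y,w_y)\colon(M,g_{c(y)})\to\Sph^3$. For some $\delta>0$,
\begin{equation}\label{down}
E_{c(y)}(F_y)=2\Area(F_y)\leq\lambda_0-\delta|y|^2.
\end{equation}
The map $w_y$ has mean zero for every $\mu\in\Pcal$. Using the components of $F_y$ as test functions, we get
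\begin{equation}\label{hersch}
\lambda(c,\mu)\Bigl(1-\Bigl|\int z_y\,d\mu\Bigr|^2\Bigr)\leq E_c(F_y).
\end{equation}
Define $\Phi_\mu(y)=\bigl(c(y),\int z_y\,d\mu\bigr)\in\Tcal\times\C$, so that $\Phi_{\mu_0}(0)=(c_0,0)$.

We claim that $d\Phi_{\mu_0}(0)$ is injective. Suppose that $y\neq0$ is in its kernel. Then $c(sy)=c_0+O(s^2)$ and $\int z_{sy}\,d\mu_0=O(s^2)$. Since $F$ is conformal, $\partial_cE_c(F)=0$ at $c_0$, and hence
\[
E_{c_0}(F_{sy})=E_{c(sy)}(F_{sy})+O(s^3).
\]
Now \eqref{down} and \eqref{hersch} give $\lambda_0-O(s^4)\leq\lambda_0-\delta s^2|y|^2+O(s^3)$, which is impossible.

Both $Y$ and $\Tcal\times\C$ have dimension $2k-1$, so $d\Phi_{\mu_0}(0)$ is invertible. Also $\Phi_\mu\to\Phi_{\mu_0}$ in $C^1$ as $\mu\to\mu_0$. For $(c,\mu)$ near $(c_0,\mu_0)$ we can therefore solve $\Phi_\mu(y)=(c,0)$ with $y$ small, and we obtain
\[
\lambda(c,\mu)\leq\lambda_0-\delta|y|^2.
\]
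If $\lambda(c,\mu)=\lambda_0$, then $y=0$ and $c=c_0$, and the components of $F$ minimize the Rayleigh quotient of $\mu$. This gives $F\mu=F\mu_0$, and so $\mu=\mu_0$.
\end{proof}

\section{Compactness}\label{S4}

With indices taken modulo $2k$, define the barrier
\[
\Bcal(c)=\sum_j\log\frac{|t_j-t_{j+1}|}{|t_j-t_{j+2}|}
=\frac12\sum_j\log\frac{|t_j-t_{j+1}||t_{j+2}-t_{j+3}|}{|t_j-t_{j+2}||t_{j+1}-t_{j+3}|}.
\]
The cross-ratios on the right lie in $(0,1)$, so $\Bcal$ is a negative smooth function on $\Tcal$. It tends to $-\infty$ at infinity. Indeed, normalize a divergent sequence so that three of the vertices stay apart. Along a subsequence, some group of at least $2$ and at most $2k-2$ vertices collides. If $t_j,t_{j+1}$ are its last two members, the $j$th cross-ratio tends to zero.

This section is devoted to the following result.

\begin{proposition}\label{compact}
Let $F_i\colon(M,g_{c_i})\to\Sph^3$ be admissible harmonic maps with $|dF_i|^2dv=\lambda_i\mu_i$, where $\lambda_i=\lambda(c_i,\mu_i)\geq\lambda_*>0$. Suppose that
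\begin{equation}\label{crit}
\partial_cE_c(F_i)+\tau_i\,d\Bcal=0\quad\text{at }c_i,\qquad 0\leq\tau_i\to0.
\end{equation}
Then, along a subsequence, $c_i$ converges in $\Tcal$ and $F_i$ converges smoothly to a map representing a point of $\Scal$.
\end{proposition}

\subsection{Local estimates}

We regard admissible maps as functions of $\zeta$ on the upper half-plane. A map \emph{over} a disk $D_R(p)$, $p\in\R$, is a map defined on the preimage of that disk in $M$. Its energy is computed on the half-disk $D_R^+(p)$. We use the $\varepsilon$-regularity and removable singularity theorems of \cite{SU}.

The Hopf differential $h\,d\zeta^2$ of an admissible harmonic map is given by $h=\langle F_\zeta,F_\zeta\rangle$, with the complex bilinear product. The function $h$ is real on $\R$, and it is holomorphic except for at most simple poles at the vertices. In the coordinates $\zeta=p+e^{s+i\omega}$,
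\begin{equation}\label{poho}
|F_s|^2-|F_\omega|^2=4\re\bigl((\zeta-p)^2h\bigr).
\end{equation}

Fix a large constant $K=K(k)$. Call $r=e^s$ a \emph{neck radius} for a vertex $p$ if no vertex satisfies $r/K<|\zeta-p|<Kr$. We say that $F$ satisfies (N) at $p$, up to radius $R$, if
\begin{equation}\tag{N}
\int_0^\pi|F_s|^2\,d\omega\leq\int_0^\pi|F_\omega|^2\,d\omega\qquad\text{at every neck radius }r\leq R.
\end{equation}
If the circle encloses no vertex other than $p$, then equality holds, by \eqref{poho} and the residue theorem. The next lemma adapts Parker's neck estimate \cite{Par}.

\begin{lemma}\label{osc}
There are $\eta,C>0$, depending only on $n$ and $k$, with the following property. Let $p$ be a vertex, and let $F$ be an admissible harmonic map over $D_{4R}(p)$ with energy $\Ecal\leq\eta$. Suppose that (N) holds up to radius $R$ at all vertices in $D_{2R}(p)$. Then $|F-F(p)|\leq C\sqrt\Ecal$ on $D_R^+(p)$.
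\end{lemma}

\begin{proof}
Given $\zeta\in D_R^+(p)$, let $p'$ be the nearest vertex and $r=|\zeta-p'|\leq R$. We can join $\zeta$ to $p'+ir$ by a path of length at most $2r$ which stays at distance at least $r$ from all vertices. By $\varepsilon$-regularity, $|F(\zeta)-F(p'+ir)|\leq C\sqrt\Ecal$. It therefore suffices to bound the oscillation of $F$ on vertical segments of length at most $R$ starting at vertices. Indeed, this bounds $|F(\zeta)-F(p')|$, and $p'+ir$ can be compared with $p$ through the points $p'+iR$ and $p+iR$.

Use the coordinates $(s,\omega)$ centered at such a vertex. We have $|F_s|\leq C\sqrt\Ecal$ on the vertical ray, and $|F_s|+|F_\omega|\leq C\sqrt\Ecal$ on the circles of neck radius. The values of $s$ which are not logarithms of neck radii have measure at most $4k\log K$. The others form at most $2k$ intervals.

Over each of these intervals, $F$ lifts to a cylinder in $M$ of circumference at most $2\pi n$. Put $\Theta(s)=\int|F_\omega|^2d\omega$. For small $\eta$, the harmonic map equation and Wirtinger's inequality give
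\[
\Theta''=2\int|F_{s\omega}|^2+|F_{\omega\omega}|^2-|dF|^2|F_\omega|^2\geq n^{-2}\Theta.
\]
Thus $\Theta(s)\leq C\Ecal e^{-d(s)/n}$, where $d(s)$ is the distance from $s$ to the ends of the interval. By (N), the same bound holds for $\int|F_s|^2d\omega$. Hence the mean of $F$ over the circles varies by at most $C\sqrt\Ecal$ along the interval, and so does $F$.
\end{proof}

The following lemma is used twice: here, to prevent vertices from colliding, and in Section \ref{S5}, to prevent the measure from concentrating.

\begin{lemma}\label{cluster}
Let $l\geq3$ be odd. There is no sequence of nonconstant admissible harmonic maps $F_i$ over disks $D_{R_i}(0)$, $R_i\to\infty$, containing exactly $l$ vertices $0=t_1^i<\dots<t_l^i=1$, such that
\begin{enumerate}[label=\emph{(\alph*)}]
\item the oscillation of $F_i$ on each $D_R^+(0)$ tends to zero;
\item \emph{(N)} holds at these vertices up to a radius independent of $i$;
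\item the Hopf differentials have the form
\[
h_i=\frac{P_i(\zeta)}{\prod_j(\zeta-t_j^i)}+e_i,
\]
where $P_i$ is a polynomial of degree at most $l-2$ whose $\zeta^{l-2}$-coefficient is $-\beta_i\leq0$, and $|e_i|\leq o(1)\beta_i$ locally uniformly on $\{|\zeta|\geq2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that such a sequence exists. We pass to subsequences without comment.

\emph{Step 1: blowing up.} Rotate the $z$-plane so that $F_i(0)=(1,0)$, and write $z_i=x_i+iy_i$. Then $x_i\to1$ locally uniformly, and $u_i=(y_i,w_i)/x_i$ solves
\begin{equation}\label{divform}
\dv(x_i^2\nabla u_i)=0.
\end{equation}
Let $a_i>0$ be the maximum of $|u_i|$ on $\overline{D_3^+}$. By the maximum principle it is attained on $|\zeta|=3$.

We claim that $u_i/a_i$ is locally bounded. The functions $\ell_\sigma(w_i)$ have a sign on each half and vanish on its boundary. The interior and boundary Harnack inequalities therefore give $|w_i|+|dw_i|\leq C_Ra_i$ for $2\leq|\zeta|\leq R$. On $|\zeta|=5/2$ we have $|h_i|\leq Ca_i^2$. By (c), the coefficients of $P_i$ are then $O(a_i^2)$, and so $|h_i|\leq C_Ra_i^2$ for $2\leq|\zeta|\leq R$. Since
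\[
h_i=(\partial_\zeta|z_i|)^2+|z_i|^2(\partial_\zeta\theta_i)^2+\partial_\zeta w_i\,\partial_\zeta\bar w_i,\qquad |z_i|^2=1-|w_i|^2,
\]
we also get $|d\theta_i|\leq C_Ra_i$ there. This proves the claim.

Let $Z\supset\{0,1\}$ be the set of limits of the vertices. Away from $Z$, the maps $u_i/a_i$ converge smoothly to a nonzero harmonic map $(y,w)$, bounded near $Z$. The even extension of $y_i/x_i$ solves \eqref{divform} across the vertices, so by the De Giorgi--Nash theorem $y$ is entire, with $y(0)=0$. By reflection, $w$ extends smoothly to each $t\in Z$, in the coordinate $\zeta$ or $(\zeta-t)^{1/n}$.

\emph{Step 2: $w$ vanishes on $Z$.} Test \eqref{divform} with $u_i$ times the square of a logarithmic cutoff. This shows that the energy of $F_i$ on $D_r^+(t)$ is at most $Ca_i^2/|\log r|$ for small $r$. By (b) and Lemma \ref{osc}, $|w|\leq C|\log r|^{-1/2}$ on $D^+_{r/8}(t)$. Hence $w(t)=0$.

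\emph{Step 3: the expansion at infinity.} By (c), there is $\beta\geq0$ with
\begin{equation}\label{hinf}
(y_\zeta)^2+w_\zeta\,\bar w_\zeta=-\beta\zeta^{-2}+O(|\zeta|^{-3}),
\end{equation}
where $\bar w_\zeta=\partial_\zeta\bar w$. Since $l$ is odd, the two unbounded edges have opposite parity. After reflecting the domain, we may assume that $w$ is real on $(1,\infty)$. In the variable $\xi=\zeta^{1/n}$, the map $w$ extends to an equivariant harmonic map on $\{|\xi|>1\}$. Thus
\[
w=\sum_{j\equiv1}a_j\xi^j+\sum_{j\equiv-1}b_j\bar\xi^{\,j},
\]
with congruences modulo $n$ and real coefficients. Each $\ell_\sigma(w)$ has a sign on one side of the mirror of $\sigma$ and vanishes on the mirror, so it grows at most linearly in $\xi$. Hence only the terms with $j\leq1$ occur. The term $b_1\bar\xi$ is possible only for $n=2$, and then $|b_1|\leq a_1$ because $w$ takes values in the sector.

In particular, $dw\to0$ as $\zeta\to\infty$. By \eqref{hinf} and Liouville's theorem, $y\equiv0$, and so $w\not\equiv0$. For $n=2$ the coefficient of $\zeta^{-1}$ in \eqref{hinf} is $a_1b_1/4$, which forces $b_1=0$. For every $n$, the coefficient of $\zeta^{-2}$ now gives
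\begin{equation}\label{ab}
a_1b_{-1}=n^2\beta\geq0.
\end{equation}

\emph{Step 4: $w$ is holomorphic.} The $1$-form $\bar w\,w_{\bar\zeta}\,d\bar\zeta$ has exterior derivative $-2i|w_{\bar\zeta}|^2$ times the area form. It is real along the real axis. Indeed, on an edge, $w$ and its tangential derivative are parallel to the mirror, while its normal derivative is perpendicular to the mirror. Applying Stokes' theorem on large half-disks and taking imaginary parts, we get
\[
-2\int_{\{\im\zeta>0\}}|w_{\bar\zeta}|^2=\frac{\pi}{n}\,a_1b_{-1}.
\]
By \eqref{ab}, $w$ is holomorphic. Then $w^n$ is real on $\R$ and extends to an entire function of at most linear growth. It is not identically zero, yet it vanishes at $0$ and at $1$ by Step 2. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{compact}}

Let $F$ be an admissible harmonic map on $M$. If the vertices move with velocities $X_j$, the first variation formula for the energy gives
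\[
\partial_cE_c(F)[X]=8\pi n\sum_jX_j\operatorname{Res}_{t_j}h.
\]
Since $h$ is determined by its residues, \eqref{crit} is equivalent to
\begin{equation}\label{hexp}
h_i=-\frac{\tau_i}{8\pi n}\sum_j\left(\frac1{(\zeta-t_j^i)(\zeta-t_{j+1}^i)}-\frac1{(\zeta-t_j^i)(\zeta-t_{j+2}^i)}\right).
\end{equation}
This holds in every half-plane coordinate, provided that the terms involving a vertex at infinity are omitted.

Consider a group of $l$ consecutive vertices, with $2\leq l\leq2k-2$. Among the terms in \eqref{hexp} involving only this group, $l-1$ have a plus sign and $l-2$ have a minus sign. If a circle of neck radius about $p$ encloses exactly this group, it follows that
\[
(\zeta-p)^2h_i=-\frac{\tau_i}{8\pi n}\bigl(1+O(1/K)\bigr)
\]
on the circle. We choose $K$ so that this implies the inequality in (N). If the circle encloses $2k-1$ vertices and the last vertex is at infinity, then $h_i=O(|\zeta|^{-3})$, and equality holds in (N).

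\emph{The measures do not concentrate.} Identify $Q$ with the closed unit disk so that the image of $\mu_i$ has center of mass at the origin \cite{Her}. Pass to a subsequence along which these measures converge to $\mu$, the eigenvalues converge to $\lambda$, and the vertices converge to the points of a finite set $Z$.

Suppose that $\mu$ has an atom at $x$. If $\mu\neq\delta_x$, an invariant logarithmic cutoff near $x$ shows that $\lambda_i\to0$. If $\mu=\delta_x$, then $x=0$, and the odd extension of such a cutoff again gives $\lambda_i\to0$. Thus $\mu$ has no atoms. By $\varepsilon$-regularity, a subsequence of $F_i$ converges smoothly away from $Z$ to a harmonic map $F=(z,w)$, with no loss of energy. In particular, $F$ is nonconstant. By \eqref{hexp}, it is weakly conformal.

\emph{The vertices do not collide.} Call a point of $Z$ odd or even according to the number of vertices converging to it. Suppose that all points are even. Then all the edges of one parity shrink to points. Take a logarithmic cutoff which vanishes near $Z$, and multiply it by the unit vector in the wall of the sector belonging to the other parity. This extends to an equivariant map $M\to\C$ with mean zero, small energy, and $L^2(\mu_i)$-norm close to one. That contradicts $\lambda_i\geq\lambda_*$.

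So there are at least two odd points. They are the vertices of a limiting polygon, and $F$ extends to an admissible harmonic map on the corresponding closed surface. By Lemma \ref{hopf}, $w\neq0$ at the even points of $Z$.

Now suppose that $l\geq2$ vertices converge to some $x\in Z$, so that $l\leq2k-1$. Choose convergent half-plane coordinates in which a vertex outside this group is at infinity. By the discussion above, (N) holds at the vertices of the group up to a fixed radius. Since $\mu$ has no atom at $x$, Lemma \ref{osc} gives $w(x)=0$. Hence $l$ is odd.

Rescale so that the group spans $[0,1]$. Hypothesis (b) of Lemma \ref{cluster} holds, and (a) follows from Lemma \ref{osc}. Hypothesis (c) follows from \eqref{hexp}. If $l\leq2k-2$, we take $\beta_i=\tau_i/8\pi n$, and $e_i$ is the sum of the terms involving vertices outside the group, which tend to infinity. If $l=2k-1$, we take $\beta_i=0$ and $e_i=0$. Lemma \ref{cluster} now gives a contradiction.

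Thus $c_i$ converges to some $c\in\Tcal$. By $\varepsilon$-regularity on $M$, a subsequence of $F_i$ converges smoothly there. The densities converge uniformly, so the eigenvalues converge to the first eigenvalue of the limit. The limit therefore represents a point of $\Scal$. \qed

\section{Mountain passes and uniqueness}\label{S5}

For $L>1/\int_M dv$, let $\Kcal_L\subset L^2(M)$ be the closed convex set of invariant probability densities with $0\leq f\leq L$. For $\tau\geq0$ we consider the functional
\[
J_\tau(c,f)=\lambda(c,f)+\tau\Bcal(c)\qquad\text{on }\Tcal\times\Kcal_L.
\]
We call $(c,f)$ \emph{critical} if there are an admissible map $U$, whose components are first eigenfunctions, and a number $b\geq1$, such that $b\int|U|^2f\,dv=1$ and
\begin{equation}\label{EL}
|U|\leq1,\qquad f=L\ \text{ a.e.\ on }\{|U|<1\},\qquad b\,\partial_cE_c(U)+\tau\,d\Bcal=0.
\end{equation}
If $|U|\equiv1$, then $b=1$ and $U$ is a harmonic map with $|dU|^2=\lambda f$. In this case the last equation is \eqref{crit}.

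\begin{lemma}\label{mp}
Every maximum point of $J_\tau$ is critical, and for $\tau>0$ the maximum is attained. Suppose that $\tau>0$ and that
\[
a:=\sup_\gamma\min_\gamma J_\tau<\min\{J_\tau(x_0),J_\tau(x_1)\},
\]
where $\gamma$ ranges over the paths from $x_0$ to $x_1$ in $\Tcal\times\Kcal_L$. Then there is a critical point at level $a$.
\end{lemma}

\begin{proof}
We have
\[
\frac1{\lambda(c,f)}=\max\left\{\int u^2f\,dv-\Bigl(\int uf\,dv\Bigr)^2\ \Big|\ \int u\,dv=0,\ E_c(u)=1\right\}.
\]
The embedding $H^1\subset L^4$ is compact. So $\lambda$ is continuous under weak convergence of $f$, and it is locally Lipschitz near $\Tcal\times\Kcal_L$. Since $\Bcal$ is proper, $J_\tau$ attains its maximum when $\tau>0$.

By the formula for the generalized gradient of a maximum \cite[Section 2.8]{Cla}, every element of $\partial J_\tau(c,f)$ has the form
\[
\bigl(\partial_cE_c(F)+\tau\,d\Bcal,\ -\lambda|F|^2+\mathrm{const}\bigr),
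\]
where the components of $F$ are first eigenfunctions and $\int|F|^2f\,dv=1$. Only invariant variations occur, so by Lemma \ref{eigenspace} we may take $F$ admissible.

We use the mountain pass theorem for locally Lipschitz functionals on a closed convex subset of a Hilbert space \cite{CDM,MP}. It provides points $x_i$, elements $p_i\in\partial J_\tau(x_i)$ and numbers $\delta_i\to0$ such that $J_\tau(x_i)\to a$ and
\[
\langle p_i,x-x_i\rangle\leq\delta_i\|x-x_i\|\qquad\text{for all }x\in\Tcal\times\Kcal_L.
\]
At a maximum point, the same holds for a constant sequence with $\delta_i=0$.

Write $x_i=(c_i,f_i)$, and let $F_i$ correspond to $p_i$. The $c_i$ are bounded, and the $F_i$ are bounded in $W^{2,4}$. Along a subsequence, $c_i\to c$, $f_i\rightharpoonup f$ and $F_i\to F$ in $C^1$. The level is preserved in the limit, $\partial_cE_c(F)+\tau\,d\Bcal=0$, and $f$ minimizes $\int|F|^2f'\,dv$ over $f'\in\Kcal_L$.

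Hence there is a number $b$ such that $f=L$ on $\{|F|^2<b\}$ and $f=0$ on $\{|F|^2>b\}$. The second set is not all of $M$, and $|F|^2$ is subharmonic on it. It is therefore empty. Thus $b\geq1$, and $U=F/\sqrt b$ satisfies \eqref{EL}.
\end{proof}

Next we show that the bound $f\leq L$ is eventually irrelevant.

\begin{proposition}\label{inactive}
Fix $\tau,\lambda_*>0$. If $L$ is sufficiently large, then $|U|\equiv1$ at every critical point with $J_\tau\geq\lambda_*$.
\end{proposition}

\begin{proof}
Suppose that there are critical points $(c_i,f_i)$ with $L_i\to\infty$, $J_\tau\geq\lambda_*$ and
\[
\Pi_i:=1-|U_i|^2\not\equiv0.
\]
Their eigenvalues $\lambda_i$ lie in $[\lambda_*,8\pi n]$, and $\Bcal(c_i)$ is bounded. We may assume that $c_i\to c$ and $f_i\,dv\to\mu$.

We claim that if $\Pi_i(x_i)>0$ and $x_i\to x$ along a subsequence, then $x$ is an atom of $\mu$. Otherwise, dilate by $\sqrt{L_i}$ about $x_i$. The rescaled densities are bounded by $1$ and tend to zero in $L^1_{\rm loc}$. So the rescaled maps converge in $C^1_{\rm loc}$ to a bounded harmonic map on $\R^2$, which is constant. The rescaled density equals $1$ on $\{\Pi_i>0\}$, so the measure of this set tends to zero locally. Hence $\Pi_i\to0$ locally uniformly. On $\{\Pi_i>0\}\cap D_1$, in the rescaled metric,
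\[
\Delta\Pi_i=2\lambda_i|U_i|^2-2|dU_i|^2\geq\lambda_*
\]
for large $i$. Then $\Pi_i-\frac{\lambda_*}8|\xi|^2$, with $\xi$ the rescaled coordinate, is subharmonic on this set, positive at the origin, and nonpositive on the boundary. This contradiction proves the claim.

Thus $\mu$ has an atom. Since $\lambda_i\geq\lambda_*$, a logarithmic cutoff shows that $\mu$ is a Dirac mass. It is invariant, so it lies at a vertex $v$. By the claim, the supports of the $\Pi_i$ shrink to $v$. Away from $v$, the $U_i$ are therefore harmonic maps to $\Sph^3$, with energy density $\lambda_if_i$ tending to zero.

Place $v$ at $\zeta=\infty$, and let the other $2k-1$ vertices span $[0,1]$. They converge to distinct points, so hypotheses (a) and (b) of Lemma \ref{cluster} hold. We now verify (c).

Use the coordinate $\xi=\zeta^{-1/n}$ at $v$. In this coordinate $dv$ has a density $\rho_i$, which converges smoothly to a positive function. Let $\Psi_i=\langle\partial_\xi U_i,\partial_\xi U_i\rangle$. Since $f_i\,d\Pi_i=L_i\,d\Pi_i$, the eigenfunction equation gives
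\[
\partial_{\bar\xi}\Psi_i=\tfrac14\lambda_iL_i\rho_i\,\partial_\xi\Pi_i.
\]
Suppose that $\Pi_i$ is supported in $\{|\xi|\leq\delta_i\}$, where $\delta_i\to0$. For $j\geq0$, the coefficient of $\xi^{-j-1}$ in the Laurent series of $\Psi_i$ outside this disk is
\[
-\frac{\lambda_iL_i}{4\pi}\int\Pi_i\,\partial_\xi(\rho_i\xi^j).
\]
By symmetry, it is real, and it vanishes unless $j\equiv1$ modulo $n$. For $j=1$ it equals $-n^2\beta_i$, where
\[
\beta_i=(1+o(1))\frac{\lambda_iL_i}{4\pi n^2}\int\Pi_i\rho_i>0.
\]
For $j>1$ it is $O(j\delta_i^{j-1})\beta_i$. Now
\[
\xi^{-j-1}d\xi^2=n^{-2}\zeta^{(j-1)/n-2}d\zeta^2.
\]
So the terms with $j>1$ contribute to $h_i$ a function $e_i$ which is $o(\beta_i)$ locally uniformly on $\C\setminus\{0\}$, and which has at most a simple pole at the vertex $0$. The difference $h_i-e_i$ is rational, has at most simple poles at the finite vertices, and equals $-\beta_i\zeta^{-2}+O(|\zeta|^{-3})$ at infinity. This is (c). It also shows that $U_i$ is nonconstant away from $v$. Lemma \ref{cluster}, with $l=2k-1$, gives a contradiction.
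\end{proof}

We can now assemble these ingredients.

\begin{theorem}\label{single}
The set $\Scal$ consists of a single point $s_0$, represented by $\xi_{n-1,k-1}$. Moreover, $\lambda(c,f)\leq\lambda(s_0)$ for every $c\in\Tcal$ and every invariant probability density $f\in L^1(M)$.
\end{theorem}

\begin{proof}
By Proposition \ref{yau}, the Lawson surface defines a point of $\Scal$. Every closed minimal surface in $\Sph^3$ has area at least $4\pi$, so $\lambda\geq8\pi$ on $\Scal$. By Proposition \ref{compact} with $\tau_i=0$, the \emph{minimum} of $\lambda$ on $\Scal$ is attained at some point $s_0$.

Suppose that $s_1$ is another point of $\Scal$. By Proposition \ref{locmax}, there is a compact neighborhood $\mathcal U$ of $s_0$ in $\Tcal\times\Pcal$ which omits $s_1$, and on which $\lambda<\lambda(s_0)$ except at $s_0$. Upper semicontinuity gives a $\delta>0$ with $\lambda\leq\lambda(s_0)-2\delta$ on $\partial\mathcal U$.

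The points $s_0$ and $s_1$ have smooth densities, so they lie in $\Tcal\times\Kcal_L$ for all large $L$. For small $\tau$, we have $J_\tau>\lambda(s_0)-\delta$ at both points. Every path joining them meets $\partial\mathcal U$, and $J_\tau\leq\lambda$. On the other hand, along the straight segment joining them, $J_\tau$ is bounded below by some $\lambda_*>0$ independent of $\tau$ and $L$. Hence the mountain pass level satisfies
\[
\lambda_*\leq a\leq\lambda(s_0)-2\delta.
\]

Choose $\tau_i\to0$, and then choose $L_i$ as in Proposition \ref{inactive}. Lemma \ref{mp} provides critical points at the corresponding levels $a_i$, and the associated maps satisfy the hypotheses of Proposition \ref{compact}. A subsequence converges to a point $s\in\Scal$. Since the conformal classes converge, $\tau_i\Bcal(c_i)\to0$, and so
\[
\lambda(s)=\lim a_i\leq\lambda(s_0)-2\delta.
\]
This contradicts the choice of $s_0$. Hence $\Scal=\{s_0\}$.

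Now let $f$ be a bounded invariant probability density, and let $c\in\Tcal$. Apply the same limiting argument to maximum points of $J_{\tau_i}$, with $L_i\geq\|f\|_\infty$. Their levels are at least $J_{\tau_i}(c,f)$, so $\lambda(s_0)\geq\lambda(c,f)$. The bound for $f\in L^1$ follows by truncation, because $\min_{a\in\R}\int(u-a)^2f\,dv$ is monotone in $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{yau} and Theorem \ref{single}, the surfaces $\Sigma$ and $\xi_{n-1,k-1}$ are the images of admissible maps $(z,w)$ and $(z_0,w_0)$ which induce the same metric on $M$, and whose components are first eigenfunctions. By Lemma \ref{eigenspace}, $z=Tz_0$ and $w=T'w_0$ for real linear maps $T,T'$. At a vertex both $dw$ and $dw_0$ are isometries, so $T'$ is orthogonal. Then $|Tz_0|=|z_0|$ everywhere. By Lemma \ref{theta}, $z_0$ takes every direction, so $T$ is orthogonal as well.
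\end{proof}

\begin{proof}[Proof of Corollary \ref{pq}]
Take $n=p+1$ in \eqref{genus}, and put $e=1-\chi(\Sigma\cap\mathcal W)\geq0$. Then $p(q+1-k)=(p+1)e$. Thus $q+1-k$ is a nonnegative multiple of $p+1$ which is at most $p$, and so it is zero. Hence $e=0$ and $k=q+1$, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eig}]
The inequality is contained in Theorem \ref{single}, and the Lawson metric attains it. Suppose that a metric $fg_c$ of unit area attains it, and choose $L>\max f$. Then $(c,f)$ is a maximum point of $J_0$ on $\Tcal\times\Kcal_L$, so it is critical. By \eqref{EL}, $|U|\equiv1$ and $\partial_cE_c(U)=0$. Thus $U$ is harmonic, and it is weakly conformal by \eqref{hexp}. Hence $(c,f\,dv)\in\Scal=\{s_0\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{poly}]
Take $n=2$ and identify $\Omega$ conformally with $Q$, for a suitable $c\in\Tcal$. The area measure of $g$ extends to an invariant $L^1$ density on $M$, of mass $4\Area(\Omega,g)$. Splitting test functions according to their parities under $\sigma_1$ and $\sigma_2$ shows that the first eigenvalue of this density is at least $\min\{\lambda_1^N,\lambda_1^{\mathrm{mix}}\}$. Theorem \ref{single} gives the inequality. For a quarter of $\xi_{k-1,1}$, the minimum equals $2$ by Proposition \ref{yau}.

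Finally, let $(M,\Gamma)$ be of Scherk type. By \cite[Theorem 8.7]{KKMS}, the supremum $\Lambda_1(M,\Gamma)$ is twice the area of an embedded minimal surface. It is shown in \cite[Section 6.1]{KMS} that this surface is invariant under the reflections in two orthogonal great spheres. Its quarter is conformal to a hemisphere with half-disks removed along the boundary, and is therefore a disk. By Theorem \ref{main}, the surface is $\xi_{\gamma,1}$.
\end{proof}

\end{document}
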